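\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\AM}{{\mathcal{AM}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmh}{Main Theorem}
\numberwithin{equation}{section}

\begin{document}

\title{Hyperbolic cantori and singular spectrum of Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger operators given by the second variation of the action along Aubry-Mather sets of analytic twist maps. We prove that the spectrum is a Cantor set of zero Lebesgue measure whenever the Aubry-Mather set is uniformly hyperbolic, for any coupling and any irrational rotation number. This confirms the absence of absolutely continuous spectrum which Avila, Khanin and Leguil predicted in the hyperbolic regime. Their conjecture that the spectrum is then pure point turns out to be false. It is purely singular continuous for every phase if the cantorus has one orbit of gaps, and for almost every phase if the rotation number is not of bounded type.
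\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about the spectral side of the transition from invariant curves to cantori. Let $\T:=\R/\Z$ and $\A:=\T\times\R$, and let $f\colon\T\to\R$ be an analytic function with zero mean. For each irrational number $\alpha$, the standard type map
$$
\psi_f\colon\A\to\A,\qquad (\varphi,r)\mapsto(\varphi+r+f(\varphi),\,r+f(\varphi))
$$
has an Aubry-Mather set $\AM_{f,\alpha}$ with rotation number $\alpha$. It consists of the recurrent orbits with this rotation number which minimize the Frenkel-Kontorova action $\sum_n \frac12(x_{n+1}-x_n)^2+F(x_n)$, where $F'=f$. Up to a sign, the Hessian of the action along such an orbit $((\varphi_n,r_n))_{n\in\Z}$ is the Schr\"odinger operator
\begin{equation}\label{phonon}
\cH\colon (u_n)_{n\in\Z}\mapsto\big(u_{n+1}+u_{n-1}+V_0(\varphi_n)u_n\big)_{n\in\Z},\qquad V_0:=-f'-2 .
\end{equation}
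Its spectrum is the phonon spectrum of an incommensurate chain of atoms.

In a family $\psi_{\lambda f}$, and for typical $\alpha$, the Aubry-Mather set is expected to be an analytic curve below a critical coupling $\lambda_{cr}(\alpha)$, and a hyperbolic Cantor set, or \textit{cantorus}, above it. Avila, Khanin and Leguil \cite{AKL} proposed that this transition should be visible in the spectral type of $\cH$. They proved that an analytic invariant curve gives rise to absolutely continuous spectrum, under an arithmetic condition on $\alpha$. On the other side of the transition they predicted that there is no absolutely continuous spectrum, and asked whether this can be deduced from hyperbolicity by an extension of Kotani theory. They also conjectured that the spectrum is pure point there. We prove the first prediction in the whole uniformly hyperbolic regime, and we disprove the second one.\\

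\textbf{Main Theorem.} Let $f$ be analytic and let $\alpha$ be irrational. If $\AM_{f,\alpha}$ is uniformly hyperbolic, then the spectrum of $\cH$ is a Cantor set of zero Lebesgue measure. For almost every orbit in $\AM_{f,\alpha}$, there is no exponentially decaying eigenfunction. The spectrum is purely singular continuous for every orbit if the gaps of $\AM_{f,\alpha}$ form a single orbit, and for almost every orbit if $\alpha$ is not of bounded type.\\

A more general statement is given in Section \ref{s main}. Uniform hyperbolicity is equivalent to the existence of a phonon gap, i.e., to the fact that $0$ is not in the spectrum \cite{AMB}. It holds for instance for the standard map with large coupling \cite{Goroff}. The theorem is not perturbative: the hyperbolicity may be arbitrarily weak, as it should be close to $\lambda_{cr}(\alpha)$. The conclusion agrees with the numerical work of Ketoja and Satija \cite{KS}, who found critical rather than localized phonons in the cantorus regime.

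Let us compare it with earlier results. Kotani \cite{Kot} showed that aperiodic ergodic potentials with finitely many values have no absolutely continuous spectrum. This is the basis of the results on zero measure spectrum for Sturmian potentials \cite{BIST}, and for locally constant \cite{DL06} or generic continuous \cite{DL22} sampling functions over Boshernitzan subshifts. Damanik and Killip \cite{DK} excluded absolutely continuous spectrum for quasi-periodic potentials with finitely many discontinuities. These results come down to finding two distinct potentials in a hull which coincide on a half-line. The potential of a cantorus has a dense set of jumps, and two of its orbits are at best asymptotic.

Exponentially asymptotic potentials can be compared by means of stable holonomies, as in the work of Avila, Damanik and Zhang \cite{ADZ} on subshifts of finite type. However, holonomies are only available at the energies $E$ where $2L(E)<\chi$. Here $L$ is the Lyapunov exponent of the Schr\"odinger cocycle, and $\chi$ is that of the cantorus. When $\chi$ is small, this is a thin region with possibly many components. It is far from $E=\infty$, where the potential is read off from the Weyl functions.

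The main point of the paper is to get from this region to infinity. We expand a Weyl function in Taylor series along stable manifolds. The $k$-th coefficient solves a cohomological equation which is resonant on the curve $2L(E)=k\chi$, and this curve is normally a natural boundary. We show that absolutely continuous spectrum would allow us to cross all these curves, one after the other. As a result, Kotani's reflectionless condition would spread from the cantorus to its stable manifolds, and then to a horseshoe, where it cannot hold. The use of a horseshoe against absolutely continuous spectrum goes back to Bourgain's note \cite{Bourgain} on the standard map, and spectra of periodic orbits are compared for a similar purpose in \cite{ADZ}.

\section{Hyperbolic cantori and Schr\"odinger operators}

Throughout the paper, $c$ and $C$ are positive constants which may change from line to line. We write $|\cdot|$ for the Lebesgue measure of a subset of $\R$, $\|\cdot\|_\T$ for the distance to the nearest integer, and $\C_+$ for the upper half-plane. For the standard facts about hyperbolic sets we refer to \cite{KH}.

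\subsection{Cantori}

Let $\psi$ be a real-analytic diffeomorphism of $\A$. A \textit{cantorus} is a compact minimal set $K$ which is the graph of a Lipschitz function over a Cantor subset of $\T$, and on which $\psi$ preserves the cyclic order. We identify $K$ with its projection when we speak of its \textit{gaps}, or of the positively oriented arc $[x,y]$ between two of its points.

The map $\psi|_K$ is the restriction of a Denjoy homeomorphism to its minimal set. Hence it has an irrational rotation number $\alpha$ and a unique invariant probability measure $\mu$. There is a continuous monotone map $\theta\colon K\to\T$ such that $\theta\circ\psi=\theta+\alpha$. It sends $\mu$ to the Lebesgue measure, it identifies the two endpoints of each gap, and it identifies no other pair of points. By Aubry-Mather theory (see \cite{Bangert}), the set $\AM_{f,\alpha}$ is either a cantorus for $\psi_f$, or a circle on which $\psi_f$ is conjugate to a rotation.

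We shall use the following classical property of continued fractions:
\begin{equation}\label{three}
\parbox{0.82\textwidth}{if $q$ is the denominator of a convergent of $\alpha$, then $q$ consecutive points of an orbit of the rotation cut $\T$ into intervals whose lengths lie between $\frac1{2q}$ and $\frac2q$.}
\end{equation}

\subsection{Gaps and bridges}

From now on, $K$ is a \textit{hyperbolic cantorus}, i.e., a cantorus which is a uniformly hyperbolic set. In particular, there is $\delta>0$ such that for $x,y\in K$,
\begin{equation}\label{expansive}
d(\psi^jx,\psi^jy)\le\delta\ \text{ for all }|j|\le n\quad\Longrightarrow\quad d(x,y)\le Ce^{-cn}.
\end{equation}
Thus every orbit of gaps contains a gap of definite length, and there is only a finite number $h$ of such orbits. They are called \textit{holes}. We denote the gaps by $I_{i,n}$, with $1\le i\le h$ and $n\in\Z$, in such a way that $I_{i,n}$ has left endpoint $\psi^np_i^-$ and right endpoint $\psi^np_i^+$. The \textit{order} of $I_{i,n}$ is $|n|$. The gaps of order at most $N$ cut $K$ into $h(2N+1)$ pieces, which we call \textit{$N$-bridges}. The \textit{jumps} of a function $a$ on $K$ are the numbers
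$$
[a]_{i,n}:=a(\psi^np_i^+)-a(\psi^np_i^-).
$$
The next lemma is close to the argument of MacKay \cite{MacKay}.

\begin{lemma}\label{l bridges}
Each $N$-bridge has diameter at most $Ce^{-cN}$, and distinct $N$-bridges are at distance at least $ce^{-CN}$. Thus a function $a$ on $K$ is H\"older if and only if its oscillation on $N$-bridges decays exponentially in $N$. In this case $[a]_{i,n}$ decays exponentially in $|n|$, and
\begin{equation}\label{purejump}
a(y)-a(x)=\sum_{I_{i,n}\subset[x,y]}[a]_{i,n},\qquad\forall\,x,y\in K.
\end{equation}
\end{lemma}

\begin{proof}
For some $N_0$, all $N_0$-bridges have diameter less than $\delta$. Since $\psi^j$ maps an $N$-bridge into an $(N-|j|)$-bridge, the first bound follows from \eqref{expansive}. The second one holds because $\psi^{\pm1}$ are Lipschitz on $K$ and $K$ is a Lipschitz graph, so that gaps of order at most $N$ have length at least $ce^{-CN}$.

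The endpoints of a gap of order $n\ge1$ lie in one $(n-1)$-bridge, which gives the decay of the jumps. Finally, if we keep only the gaps of order at most $N$ in \eqref{purejump}, the two sides differ by at most the sum of the oscillations of $a$ on the $N$-bridges. This sum is $O(Ne^{-cN})$.
\end{proof}

\subsection{Schr\"odinger operators and Kotani theory}\label{ss kotani}

Let $v\colon\A\to\R$ be bounded and real-analytic. To every point $p\in\A$, in $K$ or not, we associate the operator
$$
(\cH_pu)_n:=u_{n+1}+u_{n-1}+v(\psi^np)u_n
$$
on $\ell^2(\Z)$. Its spectrum lies in $[-b,b]$, where $b:=2+\sup|v|$. We set $\Omega:=\C\setminus[-b,b]$ and
$$
S_E(p):=\begin{pmatrix}E-v(p)&-1\\1&0\end{pmatrix}.
$$
The iterates $A_n(E,p)$, $n\in\Z$, of this cocycle send $(u_0,u_{-1})$ to $(u_n,u_{n-1})$ for every solution of $\cH_pu=Eu$. For $n\ge1$, let
$$
\ell_n(E,p):=\frac1n\log\|A_n(E,p)\|,\qquad L(E):=\lim_{n\to\infty}\int\ell_n(E,\cdot)\,d\mu,
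$$
and let $\cZ:=\{E\in\R:L(E)=0\}$. We recall the following facts (see the survey \cite{Damanik}).
\begin{enumerate}
\item[(S1)] The spectrum $\Sigma$ of $\cH_p$ is the same for all $p\in K$, and it has no isolated point. A real energy $E$ is outside $\Sigma$ if and only if $\|A_n(E,p)\|\ge ce^{cn}$ for all $p\in K$ and $n\ge0$ (Johnson \cite{Johnson}).
\item[(S2)] For every $E\in\C$, we have $\limsup_n\sup_{K}\ell_n(E,\cdot)\le L(E)$ (Furman \cite{Furman}).
\item[(S3)] Let $\cN$ be the density of states measure, i.e., the $\mu$-average of the spectral measures of the vector $\delta_0$. Then $L(E)=\int\log|E-x|\,d\cN(x)$ (Thouless formula). The upper left entry of $A_n(E,p)$ is a monic polynomial of degree $n$ in $E$, with zeros in $[-b,b]$. By unique ergodicity, the normalized counting measures $\cN_{n,p}$ of these zeros converge weakly to $\cN$, uniformly in $p\in K$.
\end{enumerate}

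We call $u_{-1}/u_0$ the \textit{slope} of the vector $(u_0,u_{-1})$, and we denote by $Y\cdot z$ the action of a matrix $Y$ on a slope $z$. For $E\in\Omega$ and $p\in\A$, the \textit{Weyl function} $m^\pm(E,p)$ is the slope of the solution which is square summable at $\pm\infty$. It is holomorphic in $E$, it does not vanish, and it satisfies
\begin{equation}\label{riccati0}
m^\pm(E,p)=E-v(p)-\frac1{m^\pm(E,\psi p)}.
\end{equation}
If $\cH_p^-$ is the restriction of $\cH_p$ to the negative integers, then $m^-(E,p)=((E-\cH^-_p)^{-1}\delta_{-1},\delta_{-1})$. Hence $m^-=O(1/E)$ at infinity, and each of its Laurent coefficients is a polynomial in finitely many values $v(\psi^{-n}p)$. The resolvent identity and the exponential decay of the Green function give
\begin{equation}\label{CT}
|m^-(E,p)-m^-(E,p')|\le C\sum_{n\ge1}e^{-cn}|v(\psi^{-n}p)-v(\psi^{-n}p')|,
\end{equation}
locally uniformly in $\Omega$. In particular, $m^-(E,\cdot)$ is H\"older on $K$. We also have
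\begin{equation}\label{mL}
\int\log|m^-(E,\cdot)|\,d\mu=-L(E),\qquad\forall\,E\in\Omega.
\end{equation}

For a Borel set $X\subset\R$, we denote by $\cR(X)$ the set of points $p\in\A$ which are \textit{reflectionless on $X$}, in the sense that
$$
m^-(E+\mathrm i0,p)=\overline{m^+(E+\mathrm i0,p)}\quad\text{for Lebesgue a.e. }E\in X.
$$

\begin{theorem}[Kotani; see \cite{Damanik}, and {\cite[Proposition 4.1]{Remling}}]\label{t kotani}
If $|X|>0$, then $\cR(X)$ is closed and invariant under $\psi^{\pm1}$. If $|\cZ|>0$, then $\mu(\cR(\cZ))=1$, and therefore $K\subset\cR(\cZ)$.
\end{theorem}

We shall also use Privalov's uniqueness theorem: a holomorphic function on a half-disc vanishes identically if it has nontangential limit zero on a subset of positive measure of the diameter.

\section{Main Theorem}\label{s main}

The proof does not use the relation between the potential and the map, so we state the result for a general sampling function.

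\begin{thmh}
Let $\psi$ be a real-analytic diffeomorphism of $\A$, and let $K$ be a hyperbolic cantorus with rotation number $\alpha$ and $h$ holes. Let $v\colon\A\to\R$ be bounded, real-analytic and not constant. Then:
\begin{enumerate}
\item $\Sigma$ is a Cantor set of zero Lebesgue measure; in particular, none of the operators $\cH_p$, $p\in K$, has absolutely continuous spectrum;
\item for $\mu$-a.e. $p$, the spectral measures of $\cH_p$ are carried by $\cZ$, and $\cH_p$ has no exponentially decaying eigenfunction;
\item if $h=1$, then $\Sigma=\cZ$, and $\cH_p$ has purely singular continuous spectrum for every $p\in K$;
\item if $\liminf_{q\to\infty}q\|q\alpha\|_\T<\frac1{2h}$, then $\cH_p$ has purely singular continuous spectrum for $\mu$-a.e. $p$.
\end{enumerate}
\end{thmh}

The condition in (4) holds for every $h$ if $\alpha$ is not of bounded type, hence for Lebesgue almost every $\alpha$.

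To recover the statement of the introduction, take $\psi=\psi_f$ and $v(\varphi,r)=V_0(\varphi)$. If $\AM_{f,\alpha}$ is uniformly hyperbolic, then it is a cantorus, because a rotation is not expansive. Moreover $f\not\equiv0$, so $v$ is not constant.

For the operators \eqref{phonon}, point (1) can be restated without any dynamical assumption.

\begin{corollary}
Let $f$ be any analytic function with zero mean, and let $\alpha$ be any irrational number. If the spectrum of \eqref{phonon} has positive Lebesgue measure, for instance if it has an absolutely continuous component, then its right edge is $E=0$.
\end{corollary}

\begin{proof}
Since the orbit minimizes the action, the spectrum lies in $(-\infty,0]$. The cocycle $S_0$ is conjugate to $D\psi_f$ by a constant matrix (see \cite{AKL} for both facts). If $0$ is not in the spectrum, then $\AM_{f,\alpha}$ is uniformly hyperbolic by Johnson's theorem, and the Main Theorem applies.
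\end{proof}

The core of the proof is the equality $|\cZ|=0$. It is obtained in two steps:
\begin{enumerate}
\item[(a)] if $|\cZ|>0$, then a whole arc of a stable manifold is reflectionless on a set of positive measure (Proposition \ref{p arc});
\item[(b)] such an arc can exist only if $v$ is constant (Proposition \ref{p rigid}).
\end{enumerate}
In Section \ref{s end} we deal with the energies where $L>0$, and with eigenvalues.

\section{Stable manifolds \& analytic continuation of Weyl functions}\label{s cont}

\subsection{Twisted cohomological equations}

Let $U\subset\C$ be open. We say that $a\colon U\times K\to\C$ is \textit{regular} if it is holomorphic in $E$, and if every point of $U$ has a neighborhood on which $a(E,\cdot)$ stays bounded in some H\"older norm. Regular functions are stable under sums, products and composition with $\psi^{\pm1}$, and under inversion when they do not vanish. By \eqref{CT}, $m^-$ is regular on $\Omega$. We often omit the variable $E$.

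Let $w$ and $g$ be regular, with $w$ nowhere zero. We consider the equation
\begin{equation}\label{cohom}
a=w\cdot a\circ\psi+g.
\end{equation}
Let $W_n:=\prod_{j=0}^{n-1}w\circ\psi^j$ and $\eta(E):=\int\log|w(E,\cdot)|\,d\mu$. The function $\eta$ is harmonic, and by unique ergodicity,
\begin{equation}\label{unif}
\tfrac1n\log|W_n(E,p)|\to\eta(E)\quad\text{uniformly on compact subsets of }U\times K.
\end{equation}

\begin{lemma}\label{l cohom}
If $\eta(E)\ne0$, then \eqref{cohom} has a unique bounded solution, namely
$$
a=\sum_{n\ge0}W_n\cdot g\circ\psi^n\quad\text{if }\eta<0,\qquad a=-\sum_{n\ge1}\frac g{W_n}\circ\psi^{-n}\quad\text{if }\eta>0.
$$
This solution is regular on $\{\eta\neq0\}$.
\end{lemma}

\begin{proof}
The formulas and the uniqueness follow by iterating \eqref{cohom} and using \eqref{unif}. Locally in $E$, the $n$-th term has supremum norm $O(e^{-cn})$ and $\beta$-H\"older norm $O(e^{Cn})$, for some $\beta>0$. By interpolation, its $\beta'$-H\"older norm is exponentially small if $\beta'$ is small enough.
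\end{proof}

For nonlinear equations over a contraction, only finitely many Taylor coefficients can prevent a formal solution from converging.

\begin{lemma}\label{l conv}
Let $\tau\colon K\to\R$ be continuous, with $|\tau|\le\tau_0<1$. Let $\Phi(p,t,\xi)\in\C^d$ be continuous, holomorphic in $(t,\xi)\in\C\times\C^d$ for $|t|,|\xi|<\rho$, bounded by $C_0$, and such that $\Phi(p,0,0)=0$. Let $u(p,t)=\sum_{j\ge1}u_j(p)t^j$ be a formal series with continuous coefficients such that
$$
u(p,t)=\Phi\big(p,t,u(\psi p,\tau(p)t)\big).
$$
Then $\sup_K|u_j|\le\rho\, r^{-j}$ for all $j$. The radius $r>0$ depends only on $\tau_0,\rho,C_0,d$ and on a bound for $u_1,\dots,u_{J-1}$, where $J=J(\tau_0,\rho,C_0,d)$.
\end{lemma}

\begin{proof}
Let $C_1$ be a Lipschitz constant of $\Phi$ for $|t|,|\xi|\le\rho/2$, and choose $J$ with $C_1\tau_0^J\le\frac12$. Let $u_{<J}$ be the part of $u$ of degree less than $J$. Choose $r\le\rho/2$ so small that for $|t|\le r$,
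$$
|u_{<J}(p,t)|\le\rho/4,\qquad \big|\Phi\big(p,t,u_{<J}(\psi p,\tau(p)t)\big)-u_{<J}(p,t)\big|\le\rho/8 .
$$
Consider the continuous functions $z(p,t)$ which are holomorphic in $|t|<r$, divisible by $t^J$ and bounded by $\rho/4$. By the Schwarz lemma, the map
$$
z\mapsto\Phi\big(p,t,(u_{<J}+z)(\psi p,\tau(p)t)\big)-u_{<J}(p,t)
$$
is a $\frac12$-contraction of this set into itself. Its fixed point gives a convergent solution $u_{<J}+z$. For $j\ge J$, the $j$-th coefficient of a solution satisfies $u_j=\tau^j\,\partial_\xi\Phi(\cdot,0,0)\,u_j\circ\psi+(\text{terms determined by }u_1,\dots,u_{j-1})$. This equation has only one bounded solution. Hence $u=u_{<J}+z$.
\end{proof}

The same proof applies when $K$ is replaced by a fixed point.

\subsection{Crossing a resonance}

In general, the curve $\{\eta=0\}$ is a natural boundary for the solution of \eqref{cohom}. Hecke's series $\sum_n\{n\alpha\}z^n$ is the model for this phenomenon. The next lemma says that if the curve can be crossed at the endpoints of the gaps, then it can be crossed at all the points of $K$, with uniform bounds. It is related in spirit to the results of Breuer and Simon \cite{BS} on power series with bounded coefficients. Here the products $W_n$ need not be bounded on the curve, and the convergence in \eqref{unif} comes with no rate. We compensate for this by using the order structure of $K$.

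\begin{lemma}[Crossing Lemma]\label{l cross}
Assume that $\eta(E_*)=0$ and $\nabla\eta(E_*)\ne0$. Let $a$ be the bounded solution of \eqref{cohom} on $\{\eta<0\}$. If the $2h$ functions $a(\cdot,p_i^\pm)$ extend holomorphically to a neighborhood of $E_*$, then $a$ extends to a regular function on a neighborhood of $E_*$.
\end{lemma}

\begin{proof}
Near $E_*$, the function $\eta$ is the real part of a holomorphic coordinate. Let $D$ be a small disc centered at $E_*$ in this coordinate, and let $D_-:=D\cap\{\eta<0\}$. We may assume that all the data are defined near $\overline D$. There is $\beta>0$ such that $[w]_{i,n}$ and $[g]_{i,n}$ are $O(e^{-\beta|n|})$ on $D$. After shrinking $D$, we have $|\eta|\le\beta/10$ on it, so that
$$
ce^{-\beta n/5}\le|W_n|\le Ce^{\beta n/5}\quad\text{on }D\times K.
$$
Iterating \eqref{cohom}, we get
\begin{equation}\label{iterate}
a(\psi^np)=\frac{a(p)}{W_n(p)}-\sum_{l=0}^{n-1}\frac{g(\psi^lp)}{W_{n-l}(\psi^lp)},\qquad n\ge0.
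\end{equation}
By this formula and its analogue for negative times, all the functions $a(\cdot,\psi^np_i^\pm)$, $n\in\Z$, extend to $D$ and are $O(e^{\beta|n|/5})$ there.

\smallskip
\textit{Step 1: asymptotics of the jumps.} Fix $i$ and write $\delta_n:=[a]_{i,n}$, $x_n:=\psi^np_i^+$. By \eqref{cohom}, we have on $D$
$$
\delta_n=w(x_n)\delta_{n+1}+s_n,\qquad s_n:=[w]_{i,n}\,a(\psi^{n+1}p_i^-)+[g]_{i,n}=O(e^{-4\beta|n|/5}).
$$
Let $n\ge0$. The identity $\delta_n=\sum_{j\ge0}W_j(x_n)s_{n+j}$ holds on $D_-$, where $a(E,\cdot)$ is bounded and $W_j\to0$. The series converges uniformly on $D$, so the identity holds on $D$, and $\delta_n=O(e^{-4\beta n/5})$. For negative indices we have
$$
\delta_{-n}=W_n(x_{-n})\Big(\delta_0+\sum_{j=1}^n\frac{s_{-j}}{W_j(x_{-j})}\Big).
$$
The bracket converges to a holomorphic function $\omega_i$ on $D$, with an error $O(e^{-3\beta n/5})$. Therefore, uniformly on $D$ and for $n\ge1$,
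\begin{equation}\label{jumps}
[a]_{i,n}=O(e^{-2\beta n/5}),\qquad[a]_{i,-n}=\omega_i\,W_n(\psi^{-n}p_i^+)+O(e^{-2\beta n/5}).
\end{equation}

We claim that all the $\omega_i$ vanish identically. Suppose that $\mathcal I:=\{i:\omega_i\not\equiv0\}$ is not empty, say $1\in\mathcal I$. We shall reach a contradiction in Steps 2--4.

\smallskip
\textit{Step 2: choice of an arc.} Let $q$ be a large denominator of a convergent of $\alpha$, and let $c_0:=1/(20h)$. The points $\psi^jp_1^+$, $0\le j<q$, cut the circle into $q$ arcs. By \eqref{three}, each arc contains at most five among any $q$ consecutive gaps of an orbit. Hence at least $q/5$ arcs contain a gap $I_{1,-n}$ with $1\le n\le q$. On the other hand, at most $q/10+h$ arcs contain a gap of order at most $c_0q$.

So one of the arcs, $J=[x,y]$, contains a gap $I_{1,-n}$ with $1\le n\le q$, and no gap of order at most $c_0q$. We consider the holomorphic function on $D$
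$$
\Delta_q(E):=a(E,y)-a(E,x).
$$

\smallskip
\textit{Step 3: upper bound.} By Lemma \ref{l bridges}, $d(x,y)\le Ce^{-cq}$. Since $a$ is regular on $D_-$, we have $|\Delta_q|\le Ce^{-cq}$ on a fixed closed disc in $D_-$.

Next, let $\varepsilon>0$. On $D\cap\{\eta\le-\varepsilon\}$, the function $a$ is bounded. On $D\cap\{\eta\ge-\varepsilon\}$, \eqref{unif} and \eqref{iterate} give $|\Delta_q|\le C_\varepsilon e^{2\varepsilon q}$. Hence $\sup_D|\Delta_q|\le e^{o(q)}$. By the two-constants theorem \cite{Ransford}, there are a neighborhood $D'$ of $E_*$ and a number $\sigma>0$ such that
\begin{equation}\label{upper}
\sup_{D'}|\Delta_q|\le e^{-\sigma q}\quad\text{for all large }q.
\end{equation}

\smallskip
\textit{Step 4: lower bound.} Fix $E\in D'\cap D_-$ such that $\omega_i(E)\ne0$ for all $i\in\mathcal I$, and such that $\eta=\eta(E)$ satisfies
\begin{equation}\label{etasmall}
2|\eta|<\min(\sigma,\,2\beta c_0/5).
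\end{equation}
The constants below may depend on $E$, but not on $q$. By \eqref{purejump} and \eqref{jumps},
\begin{equation}\label{sumJ}
\Delta_q(E)=\sum_{\substack{i\in\mathcal I,\ n\ge1\\ I_{i,-n}\subset J}}\omega_i\,W_n(\psi^{-n}p_i^+)+O(e^{-2\beta c_0q/5}).
\end{equation}
Let $(i_0,n_0)$ be a term of this sum with the smallest $n$, so that $n_0\le q$. We show that it dominates the others.

If $(i,n)$ is another term, then the two gaps have distinct images under $\theta$, and both images lie in $\theta(J\cap K)$. Thus
$$
0<\|\theta(p_i^+)-\theta(p_{i_0}^+)-(n-n_0)\alpha\|_\T\le2/q.
$$
This forces $n-n_0\ge k_q$, for some sequence $k_q\to\infty$.

Moreover, every gap lies in at most five of the arcs $[\psi^jx,\psi^jy]$, $0\le j<q$. Applying \eqref{purejump} to $\log|w|$, we obtain the Denjoy type estimate
$$
\Big|\log\frac{|W_{n_0}(z)|}{|W_{n_0}(z')|}\Big|\le5\sum_{i,n}\big|[\log|w|]_{i,n}\big|\le C,\qquad\forall\,z,z'\in J\cap K.
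$$
Since $W_n=W_{n_0}\cdot W_{n-n_0}\circ\psi^{n_0}$, it follows from \eqref{unif} that
$$
|W_n(\psi^{-n}p_i^+)|\le Ce^{-|\eta|(n-n_0)/2}\,|W_{n_0}(\psi^{-n_0}p_{i_0}^+)|.
$$
So the other terms of the sum add up to $o(1)$ times the term $(i_0,n_0)$. The latter has modulus at least $ce^{-2|\eta|q}$. By \eqref{etasmall}, the error term in \eqref{sumJ} is negligible as well, and $|\Delta_q(E)|\ge ce^{-2|\eta|q}$ for large $q$. As $2|\eta|<\sigma$, this contradicts \eqref{upper}. The claim is proved.

\smallskip
\textit{Step 5: the extension.} We now have $[a]_{i,n}=O(e^{-2\beta|n|/5})$ uniformly on $D$, for all $n\in\Z$. The formula
$$
a(E,p):=a(E,p_1^+)+\sum_{I_{i,n}\subset[p_1^+,p]}[a]_{i,n}(E)
$$
defines a holomorphic function of $E\in D$ for each $p\in K$. It agrees with $a$ on $D_-$, by \eqref{purejump}. Its oscillation on $N$-bridges is $O(e^{-2\beta N/5})$, so it is regular.
\end{proof}

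\subsection{Stable manifolds \& holonomies}

The stable bundle of $K$ is H\"older, and it is trivial since $K$ is totally disconnected. Using an adapted norm, we choose a H\"older vector field $e_1$ spanning it, such that
$$
D\psi_p\,e_1(p)=\tau(p)\,e_1(\psi p),\qquad 0<|\tau|\le e^{-\kappa},
$$
for some $\kappa>0$. We set $\chi:=-\int\log|\tau|\,d\mu\ge\kappa$ and $\tau_n:=\prod_{j=0}^{n-1}\tau\circ\psi^j$. We need the usual nonstationary linearization of the stable manifolds.

\begin{lemma}\label{l stable}
There are $r_0>0$ and H\"older maps $e_j\colon K\to\R^2$, $j\ge2$, such that the series $\gamma_p(t):=p+\sum_{j\ge1}e_j(p)t^j$ converges uniformly for $p\in K$ and complex $|t|\le r_0$, and
$$
\psi(\gamma_p(t))=\gamma_{\psi p}(\tau(p)t).
$$
The arcs $\gamma_p((-r_0,r_0))$ are local stable manifolds of uniform size.
\end{lemma}

\begin{proof}
Write the equation as $\gamma_p(t)=\psi^{-1}(\gamma_{\psi p}(\tau(p)t))$. At order $j\ge2$, it reads
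$$
e_j=\tau^j(D\psi)^{-1}e_j\circ\psi+g_j,
$$
where $g_j$ is a polynomial in $e_1\circ\psi,\dots,e_{j-1}\circ\psi$ with H\"older coefficients. By hyperbolicity, $\|\tau_n^j(D\psi^n)^{-1}\|\le C|\tau_n|^{j-1}\le Ce^{-\kappa n}$. So there is a H\"older solution, given by a series as in Lemma \ref{l cohom}. The convergence of $\gamma_p$ follows from Lemma \ref{l conv}. Finally, $\gamma_p'(0)=e_1(p)\neq0$, and for small $r_0$ the forward orbit of $\gamma_p(t)$ stays close to that of $p$. This gives the last assertion.
\end{proof}

We take $r_0$ so small that $v(\gamma_p(t))=\sum_{j\ge0}v_j(p)t^j$ is holomorphic and uniformly bounded for $|t|\le r_0$. The coefficients $v_j$ are H\"older.

\medskip
\textit{In the rest of Section \ref{s cont}, we assume that $|\cZ|>0$.} Let $E_0\in\cZ$ be a density point of $\cZ$. By (S2), $\sup_K\ell_n(E_0,\cdot)<\kappa/4$ for some $n$. Hence there is a disc $D_0\subset\C$ centered at $E_0$ such that
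\begin{equation}\label{bunch}
\|A_n(E,p)\|\le Ce^{\kappa n/4},\qquad\forall\,E\in D_0,\ p\in K,\ n\ge0.
\end{equation}
Let $\cZ_0:=\cZ\cap D_0$ and $D_0^+:=D_0\cap\C_+$. Then $|\cZ_0|>0$, and $K\subset\cR(\cZ_0)$ by Theorem \ref{t kotani}.

\begin{lemma}\label{l hol}
The stable holonomy
$$
Y(E,p,t):=\lim_{n\to+\infty}A_n(E,\gamma_p(t))^{-1}A_n(E,p)
$$
exists uniformly for $E\in D_0$, $p\in K$, $|t|<r_0$, and it is holomorphic in $(E,t)$. For real $t$, the point $\gamma_p(t)$ belongs to $\cR(\cZ_0)$ if and only if
\begin{equation}\label{holid}
m^-(E,\gamma_p(t))=Y(E,p,t)\cdot m^-(E,p),\qquad\forall\,E\in D_0^+.
\end{equation}
\end{lemma}

\begin{proof}
Let $Y_n$ be the $n$-th term of the sequence. At the site $n$, the potentials of $p$ and $\gamma_p(t)$ differ by $O(e^{-\kappa n})$. So by \eqref{bunch},
$$
Y_{n+1}=Y_n\,A_n(E,p)^{-1}\big(\mathrm I+O(e^{-\kappa n})\big)A_n(E,p)=Y_n\big(\mathrm I+O(e^{-\kappa n/2})\big).
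$$
This proves the convergence, and it shows that $A_n(E,\gamma_p(t))\,Y=A_n(E,p)+O(e^{-\kappa n/4})$. For real $t$, it follows that $m^+(E,\gamma_p(t))=Y\cdot m^+(E,p)$ on $D_0^+$.

Now $Y$ is real for real $E$ and $t$, and $p\in\cR(\cZ_0)$. Hence $\gamma_p(t)\in\cR(\cZ_0)$ if and only if the two sides of \eqref{holid} have the same boundary values a.e. on $\cZ_0$. By Privalov's theorem, this is equivalent to \eqref{holid}.
\end{proof}

We know that \eqref{holid} holds when $\gamma_p(t)\in K$. Our aim is to prove it for all small real $t$. For $E\in D_0^+$, we expand the right-hand side:
$$
M(E,p,t):=Y(E,p,t)\cdot m^-(E,p)=\sum_{k\ge0}a_k(E,p)\,t^k,\qquad a_0=m^-.
$$
Since $Y=\mathrm I+O(t)$, the function $M$ is holomorphic and bounded on a disc around $t=0$, uniformly in $p$ and locally uniformly in $E$. The relation $Y(\psi p,\tau(p)t)\,S_E(p)=S_E(\gamma_p(t))\,Y(p,t)$ gives
\begin{equation}\label{riccati}
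M(p,t)=E-v(\gamma_p(t))-\frac1{M(\psi p,\tau(p)t)}.
\end{equation}

\subsection{Continuation of the Taylor coefficients}

By the Thouless formula, $\partial_yL(x+\mathrm iy)>0$ for $y>0$, and near infinity $e^{L}$ is the modulus of a conformal coordinate. Fix $L_0>\kappa$ so large that $\{L>L_0\}$ lies in $\Omega$ and is mapped by this coordinate onto the exterior of a disc. Let
$$
U:=\{E\in\C_+:\operatorname{Re}E\in D_0\}\cup\{L>L_0\}.
$$
This is a connected open subset of $\Omega$ on which $\nabla L\ne0$. We claim that for each $k\ge1$,
\begin{equation}\label{Uk}
U_k:=U\cap\{2L<k\chi\}\ \text{ is connected and contains }D_0^+.
\end{equation}
Indeed, $L\le\kappa/4$ on $D_0$. The part of $U_k$ which lies in the vertical half-strip is a union of vertical segments, each of which meets $D_0^+$. The set $\{L_0<L<k\chi/2\}$ is either empty, or an annulus which meets these segments.

\begin{prop}\label{p jets}
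Every coefficient $a_k$ extends to a regular function on $U$.
\end{prop}

\begin{proof}
This is true for $k=0$. Let $k\ge1$, and assume that it is true for $a_0,\dots,a_{k-1}$. Set $M_{<k}:=\sum_{j<k}a_jt^j$. By analytic continuation, $M_{<k}$ solves \eqref{riccati} up to order $k-1$ for all $E\in U$. Therefore
\begin{equation}\label{trunc}
E-v(\gamma_p(t))-\frac1{M_{<k}(\psi p,\tau(p)t)}=M_{<k}(p,t)+g(p)\,t^k+O(t^{k+1}),
\end{equation}
where $g$ is regular on $U$, and the error is uniform on compact subsets of $U\times K$. The terms of order $k$ in \eqref{riccati} show that on $D_0^+$, the function $a_k$ is a bounded solution of \eqref{cohom} with this $g$ and with
$$
w:=\frac{\tau^k}{(m^-\circ\psi)^2}.
$$
By \eqref{mL}, we have $\eta=2L-k\chi$. Thus Lemma \ref{l cohom} extends $a_k$ to $U_k$, and it also provides a regular solution on $U\cap\{\eta>0\}$.

It is enough to show that $a_k|_{U_k}$ has a regular extension to a neighborhood of each point $E_*\in U\cap\{\eta=0\}$. Such an extension solves \eqref{cohom}, so by uniqueness it agrees with the solution on the other side. We now check the hypothesis of the Crossing Lemma. By \eqref{cohom}, we may replace the points $p_i^\pm$ by forward iterates.

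Let $p$ be either endpoint of a gap $I_{i,n_1}$ with $n_1$ large, and let $p'$ be the other endpoint. By Lemma \ref{l bridges}, their forward orbits stay close. So $p'=\gamma_p(t_0)$ for some real $t_0\ne0$, and $\psi^np'=\gamma_{\psi^np}(t_n)$ with $t_n:=\tau_n(p)t_0$. For $n\ge0$, we define holomorphic functions on $U$ by
$$
y_n:=m^-(\psi^np'),\qquad z_n:=M_{<k}(\psi^np,t_n),\qquad F_n:=\frac{y_n-z_n}{t_n^k},\qquad G_n:=W_n(p)F_n .
$$
Let $Q\subset U$ be compact. Subtracting \eqref{trunc} from \eqref{riccati0}, we get on $Q$, for large $n$,
$$
y_n-z_n=\frac{y_{n+1}-z_{n+1}}{y_{n+1}z_{n+1}}+g(\psi^np)\,t_n^k+O(t_n^{k+1}).
$$
Both $y_n$ and $z_n$ are exponentially close to $m^-(\psi^np)$. So there is $\beta=\beta(Q)>0$ such that on $Q$,
\begin{equation}\label{Gn}
G_n=\big(1+O(e^{-\beta n})\big)G_{n+1}+W_n(p)\big(g(\psi^np)+O(e^{-\beta n})\big).
\end{equation}

If $Q\subset U_k$, then $W_n$ is exponentially small on $Q$, and \eqref{Gn} shows that $G_n$ converges uniformly on $Q$. The limit $G_\infty$ is holomorphic on $U_k$. Here is where Kotani's theorem enters. Since $\psi^np'\in K\subset\cR(\cZ_0)$, Lemma \ref{l hol} gives $y_n=M(\psi^np,t_n)$ on $D_0^+$. Hence for $E\in D_0^+$, the sequence $F_n(E)$ is bounded, and $G_\infty(E)=0$. By \eqref{Uk},
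\begin{equation}\label{Ginf}
G_\infty=0\quad\text{on }U_k.
\end{equation}

Now let $Q$ be a closed disc around $E_*$. Keeping the same $\beta$, we shrink $Q$ until $|\eta|\le\beta/10$ on it. Then $W_n=O(e^{\beta n/5})$ on $Q$. Solving \eqref{Gn} for $G_{n+1}$, we see that $G_n=O(e^{\beta n/5})$ as well. Using \eqref{Gn} once more, we obtain
$$
R_n:=G_n-G_{n+1}-W_n(p)\,g(\psi^np)=O(e^{-4\beta n/5}).
$$
So the function $G_0-\sum_{n\ge0}R_n$ is holomorphic in the interior of $Q$. On $Q\cap U_k$, by \eqref{Ginf}, it is equal to
$$
G_\infty+\sum_{n\ge0}W_n(p)\,g(\psi^np)=a_k(\cdot,p).
$$
Thus $a_k(\cdot,p)$ extends to a neighborhood of $E_*$, and Lemma \ref{l cross} completes the induction.
\end{proof}

\subsection{A reflectionless arc}

\begin{prop}\label{p arc}
If $|\cZ|>0$, then there is $r>0$ such that $\gamma_p((-r,r))\subset\cR(\cZ_0)$ for all $p\in K$.
\end{prop}

\begin{proof}
By Proposition \ref{p jets}, $M=\sum_ka_kt^k$ is a formal solution of \eqref{riccati} for every $E\in U$. Let us write this equation in the forward form
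\begin{equation}\label{forward}
M(\psi p,\tau(p)t)=\frac1{E-v(\gamma_p(t))-M(p,t)}.
\end{equation}
At order $k\ge1$, it gives $\tau^k\,a_k\circ\psi=(m^-\circ\psi)^2(a_k+P_k)$, where $P_k$ is a polynomial in $m^-\circ\psi$, $v_1,\dots,v_k$ and $a_1,\dots,a_{k-1}$. Since $m^-=O(1/E)$, we get by induction that $\sup_K|a_k(E,\cdot)|\to0$ as $E\to\infty$. So each $a_k$ is holomorphic at infinity and vanishes there.

Choose $R$ such that $\{|E|\ge R\}\subset U$. Let $U'$ be a connected open set, relatively compact in $U$, which contains the circle $|E|=R$ and meets $D_0^+$. We apply Lemma \ref{l conv} to $u=M-m^-$, with
$$
\Phi(p,t,\xi)=v(p)-v(\gamma_p(t))+\frac1{m^-(\psi p)}-\frac1{m^-(\psi p)+\xi}.
$$
It gives $r\in(0,r_0)$ such that $|a_k|\le C(2r)^{-k}$ on $U'\times K$, for all $k$. By the maximum principle, $|a_k|\le C(2r)^{-k}R/|E|$ for $|E|\ge R$. Hence $M$ is holomorphic for $E\in U'':=U'\cup\{|E|>R\}$ and $|t|<r$, and it is $O(1/E)$ at infinity.

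Fix $p\in K$. We compare the Laurent expansions at infinity of $M(E,p,t)$ and of $m^-(E,\gamma_p(t))$, for $t\in(-r,r)$. The coefficients of both are real-analytic in $t$ on this interval. For the second function, this is because they are polynomials in finitely many of the functions $v(\psi^{-j}\gamma_p(t))$.

Let $n\ge1$, and suppose that $t$ is real with $|t|<r\min_K|\tau|^n$. Then we can apply \eqref{forward} $n$ times, starting from $\psi^{-n}p$. Thus $M(E,p,t)$ is the image of a quantity $O(1/E)$ by the successive maps
$$
z\mapsto\frac1{E-v(\psi^{-j}\gamma_p(t))-z},\qquad j=n,\dots,1 .
$$
By \eqref{riccati0}, the same is true of $m^-(E,\gamma_p(t))$. Each of these maps multiplies differences by $O(E^{-2})$. So the first $2n$ Laurent coefficients of the two functions agree for $t$ near $0$, and by analyticity they agree for all $t\in(-r,r)$. Since $n$ is arbitrary and $U''$ is connected,
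$$
m^-(E,\gamma_p(t))=M(E,p,t),\qquad\forall\,E\in U'',\ t\in(-r,r).
$$
After decreasing $r$, this gives \eqref{holid} on a small disc in $U''\cap D_0^+$, and therefore on $D_0^+$. We conclude by Lemma \ref{l hol}.
\end{proof}

\section{Horseshoes \& rigidity of reflectionless potentials}

For a periodic point $P$, we denote by $\Sigma_P$ the spectrum of $\cH_P$. We use some standard facts from Floquet theory \cite{Teschl}. If $\psi^NP=P$ and $\Delta(E):=\operatorname{tr}A_N(E,P)$, then $\Sigma_P$ is a finite union of intervals, and it differs from $\Sigma_P^\circ:=\{E\in\R:|\Delta(E)|<2\}$ by a finite set. The density of states measure $\cN_P$ is the equilibrium measure of $\Sigma_P$, and $\int\Delta^2\,d\cN_P=2$. Outside $\Sigma_P$, the two Weyl directions are real and distinct. Hence
\begin{equation}\label{inspec}
P\in\cR(X)\quad\Longrightarrow\quad|X\setminus\Sigma_P|=0.
\end{equation}

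\begin{lemma}\label{l periodic}
Let $P$ be a periodic saddle, with stable manifold $\cW^s(P)$. If $\cW^s(P)\subset\cR(X)$ for some set $X$ with $|X|>0$, then $\cW^s(P)\subset\cR(\Sigma_P)$.
\end{lemma}

\begin{proof}
Let $N$ be the period of $P$. Let $\gamma(t)$, $|t|<r$, be an analytic parametrization of the local stable manifold such that $\psi^N\gamma(t)=\gamma(\tau t)$, where $0<|\tau|<1$. Set $B(E,t):=A_N(E,\gamma(t))$. For $E\in\C_+$, the matrix $B(E,0)$ has eigenvalues $\rho(E)^{\pm1}$, with $|\rho|<1$, and eigenvectors $u_0^\pm(E)=(1,m^\pm(E,P))$. These extend holomorphically across $\Sigma_P^\circ$, where the two signs are exchanged by complex conjugation.

We look for power series $u^\pm(E,t)=\sum_{j\ge0}u_j^\pm(E)t^j$ such that
\begin{equation}\label{jost}
B(E,t)\,u^\pm(E,t)=\rho(E)^{\pm1}\,u^\pm(E,\tau t).
\end{equation}
The coefficient of order $j\ge1$ is obtained by inverting $B(E,0)-\rho^{\pm1}\tau^j$. This is possible near $\Sigma_P^\circ$, and on $\C_+$ outside the closed discrete set
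$$
\Theta:=\{E\in\C_+:\rho(E)^2=\tau^j\text{ for some }j\ge1\}.
$$
By Lemma \ref{l conv}, the series converge near $t=0$, locally uniformly in $E$. Equation \eqref{jost} extends them to $|t|<r$ and shows that they do not vanish. For real $t$ and $E\in\Sigma_P^\circ$, we have $u^-=\overline{u^+}$.

Fix a real $t$. By \eqref{jost}, $A_{nN}(E,\gamma(t))\,u^+(E,t)=\rho^nu^+(E,\tau^nt)$. So the slope of $u^+$ is $m^+(E,\gamma(t))$ for $E\in\C_+\setminus\Theta$. Therefore, at a.e. energy in $\Sigma_P^\circ$, the reflectionless condition for $\gamma(t)$ means that $m^-(E+\mathrm i0,\gamma(t))$ is the slope of $u^-(E,t)$.

By assumption and by \eqref{inspec}, this holds on a subset of positive measure of $\Sigma_P^\circ$. By Privalov's theorem, $m^-(E,\gamma(t))$ is the slope of $u^-(E,t)$ on the whole connected set $\C_+\setminus\Theta$. Taking boundary values on $\Sigma^\circ_P$, we get $\gamma(t)\in\cR(\Sigma_P)$. The lemma follows, since $\cR(\Sigma_P)$ is invariant.
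\end{proof}

\begin{prop}\label{p rigid}
Suppose that $\gamma_p((-r,r))\subset\cR(X)$ for some $p\in K$, $r>0$, and $X$ with $|X|>0$. Then $v$ is constant.
\end{prop}

\begin{proof}
The point $p$ is recurrent and not periodic. By the Anosov closing lemma, it is a limit of distinct periodic saddles whose orbits stay near $K$. Their local stable and unstable manifolds have uniform size and are uniformly transverse. Hence two such saddles close to $p$ are homoclinically related, and their unstable manifolds cross the arc $\gamma_p((-r,r))$ transversally. Let $P$ be one of them, and let $N$ be its period.

By the inclination lemma, the backward iterates of the arc accumulate on all of $\cW^s(P)$. As $\cR(X)$ is closed and invariant, we get $\cW^s(P)\subset\cR(X)$.

Since $P$ has a transverse homoclinic point, it belongs to a horseshoe $\Lambda$, on which an iterate of $\psi^N$ is conjugate to a full shift. For any two periodic points $Q,Q'\in\Lambda$, the closure of $\cW^s(Q)$ contains $\cW^s(Q')$, again by the inclination lemma. In particular $\cW^s(Q)\subset\cR(X)$. By Lemma \ref{l periodic}, $\cW^s(Q)\subset\cR(\Sigma_Q)$, and so $Q'\in\cR(\Sigma_Q)$. By \eqref{inspec}, $\Sigma_Q\subset\Sigma_{Q'}$. Thus all the periodic points $Q\in\Lambda$ have the same spectrum $\Sigma_P$, and the same density of states $\cN_P$.

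We deduce that their potentials are all $N$-periodic, by means of the ``magic formula'' of \cite{DKS}. Let $\Delta(E):=\operatorname{tr}A_N(E,P)$, a monic polynomial of degree $N$. The entries of the matrix $\Delta(\cH_Q)$ at distance $N$ from the diagonal are equal to $1$. The average over a period of the squared norms of its rows is $\int\Delta^2\,d\cN_Q=\int\Delta^2\,d\cN_P=2$. So all the other entries vanish, and $\Delta(\cH_Q)$ is the sum of the shifts by $N$ and $-N$. Since $\cH_Q$ commutes with this operator, its potential is $N$-periodic.

Periodic points are dense in $\Lambda$, so the potential of every $z\in\Lambda$ is $N$-periodic. For $z\in\Lambda\cap\cW^s(P)$, this gives $v(z)=\lim_nv(\psi^{nN}z)=v(P)$. Such points are dense, hence $v=v(P)$ on $\Lambda$.

The local stable manifold of a periodic point $Q\in\Lambda$ is an analytic arc along which $\Lambda$ accumulates at $Q$. So $v=v(P)$ on this arc. Letting $Q$ tend to $P$, we obtain pairwise disjoint arcs which converge to the local stable manifold of $P$. By analyticity, $v=v(P)$ on every short segment which crosses this manifold transversally. Thus $v$ is constant on an open set, and therefore on $\A$.
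\end{proof}

Propositions \ref{p arc} and \ref{p rigid} give the extension of Kotani's theorem that we were looking for.

\begin{corollary}\label{c kotani}
If $v$ is not constant, then $|\cZ|=0$.
\end{corollary}

\section{Positive Lyapunov exponents \& eigenvalues}\label{s end}

\subsection{Energies with positive Lyapunov exponent}

The next result adapts to our setting the uniformity argument of Damanik and Lenz \cite{DL06}. When $h>1$, Boshernitzan's condition is not available, and we use potential theory instead.

\begin{prop}\label{p nuh}
The set $\Sigma\setminus\cZ$ has zero Lebesgue measure and zero $\cN$-measure. It is empty if $h=1$.
\end{prop}

\begin{proof}
For $E\in[-b,b]$, let $\varepsilon_n(E):=\sup_K|\ell_n(E,\cdot)-L(E)|$. We first note that
\begin{equation}\label{AP}
L(E)>0\ \text{ and }\ \liminf_{n\to\infty}\big(\varepsilon_n(E)+\varepsilon_{2n}(E)\big)=0\quad\Longrightarrow\quad E\notin\Sigma.
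\end{equation}
This is a simple case of the avalanche principle \cite{GS}. Along a subsequence of integers $n$, and uniformly in $p$, the matrices $B_j:=A_n(E,\psi^{jn}p)$ satisfy $\|B_j\|=e^{nL+o(n)}$ and $\|B_{j+1}B_j\|=e^{2nL+o(n)}$. So the image of the most expanded direction of $B_j$ makes an angle at least $e^{-o(n)}$ with the most contracted direction of $B_{j+1}$. Consider a vector which makes an angle at least $e^{-nL/4}$ with the most contracted direction of $B_j$. It is stretched by a factor at least $e^{nL/2}$, and its image is within an angle $e^{-nL}$ of the image of the most expanded direction. Hence it satisfies the same assumption for $B_{j+1}$. This gives uniform exponential growth, and \eqref{AP} follows from (S1).

Next, by Lemma \ref{l bridges}, there is an integer $B$ with the following property. If $n$ is large, if $p$ and $p'$ lie in the same $Bn$-bridge, and if $E\in[-b,b]$, then $\|A_n(E,p)-A_n(E,p')\|\le1$. Consequently,
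\begin{equation}\label{slow}
|\ell_n(E,p)-\ell_n(E,\psi^jp')|\le C(|j|+1)/n,\qquad\forall\,j\in\Z.
\end{equation}

Assume first that $h=1$. Fix $E$ and $\delta\in(0,1)$. Let $q$ be a large denominator of a convergent of $\alpha$, and let $n$ be either $\lfloor q/(5B)\rfloor$ or twice this number. Then $2Bn+1\le q$. By \eqref{three}, the image under $\theta$ of any $Bn$-bridge contains an interval of length $1/(2q)$, and the first $q$ rotates of this interval do not overlap. So the union of the first $\lfloor\delta n\rfloor$ iterates of the bridge has measure at least $c\delta$. By Kingman's theorem, for large $q$ this union contains a point where $|\ell_n-L(E)|<\delta$. By \eqref{slow}, $\varepsilon_n(E)\le C\delta$. Thus \eqref{AP} applies to every $E$ with $L(E)>0$.

Now let $h$ be arbitrary. Let $\nu$ be a finite measure on $[-b,b]$ whose potential $\phi_\nu(x):=\int\log|E-x|\,d\nu(E)$ is continuous. By (S3), uniformly in $p\in K$,
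$$
\int\ell_n(E,p)\,d\nu(E)\ge\int\phi_\nu\,d\cN_{n,p}\longrightarrow\int\phi_\nu\,d\cN=\int L\,d\nu .
$$
Together with (S2) and dominated convergence, this gives
\begin{equation}\label{L1}
\sup_{p\in K}\int|\ell_n(E,p)-L(E)|\,d\nu(E)\longrightarrow0.
\end{equation}
Fix $\delta\in(0,1)$. Let $\mathcal P_n$ be the set of points $\psi^jp_i^+$, where $|j|\le Bn$ and $j$ is a multiple of $\lfloor\delta n\rfloor$. It has at most $C/\delta$ elements. Every $Bn$-bridge contains a point $\psi^jp_i^+$ with $|j|\le Bn$. So by \eqref{slow}, for large $n$,
$$
\varepsilon_n(E)\le C\delta+\sum_{p\in\mathcal P_n}|\ell_n(E,p)-L(E)|.
$$
By \eqref{L1}, and since $\delta$ is arbitrary, $\int\varepsilon_n\,d\nu\to0$. Fatou's lemma and \eqref{AP} then show that $\nu(\Sigma\setminus\cZ)=0$.

This applies to the Lebesgue measure on $[-b,b]$. As for $\cN$, its potential $L$ is finite. By Lusin's theorem, there are compact sets $F$ of $\cN$-measure arbitrarily close to $1$ such that $L|_F$ is continuous. The potentials of $\cN|_F$ and $\cN|_{\R\setminus F}$ are upper semicontinuous and add up to $L$, so their restrictions to $F$ are continuous. By the continuity principle \cite[Theorem 3.1.3]{Ransford}, the potential of $\cN|_F$ is continuous everywhere. Taking $\nu=\cN|_F$ concludes the proof.
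\end{proof}

\subsection{Absence of eigenvalues}

If $E\in\cZ$, then by (S2),
\begin{equation}\label{subexp}
\sup_{p\in K}\|A_n(E,p)\|\le e^{o(|n|)}.
\end{equation}
When $h=1$, this allows us to conjugate the cocycle to one which takes only two values. We can then use the following result.

\begin{theorem}[Damanik-Lenz \cite{DL03}]\label{t DL}
Take any element of a two-sided Sturmian subshift, and replace its two letters by two noncommuting finite words of real numbers. The Schr\"odinger operator with the resulting (quasi-Sturmian) potential has no eigenvalue.
\end{theorem}

\begin{prop}\label{p onehole}
If $h=1$, then no energy $E\in\cZ$ is an eigenvalue of an operator $\cH_p$, $p\in K$.
\end{prop}

\begin{proof}
Fix $E\in\cZ$. Write $I_n:=I_{1,n}$ and $x_n^\pm:=\psi^np_1^\pm$. Let
$$
Y_n:=\lim_jA_j(E,x_n^+)^{-1}A_j(E,x_n^-)\in\mathrm{SL}(2,\R),
$$
where $j\to+\infty$ if $n\ge1$, and $j\to-\infty$ if $n\le0$. We have $d(x_n^-,x_n^+)\le Ce^{-c|n|}$. Using \eqref{subexp} and arguing as in Lemma \ref{l hol}, we see that the limits exist and that $Y_n=\mathrm I+O(e^{-c|n|})$. Moreover,
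$$
Y_{n+1}S_E(x_n^-)=S_E(x_n^+)Y_n\qquad\text{for }n\ne0.
$$

For $p\in K$, let $Z(p)$ be the ordered product of the matrices $Y_n$ over the gaps $I_n\subset[x_1^+,p]$, where the gaps closer to $p$ stand on the left. The product converges absolutely. The map $Z$ is H\"older by Lemma \ref{l bridges}, and $Z(x_n^+)=Y_nZ(x_n^-)$ for $n\ne1$. Hence the H\"older cocycle
$$
\widehat S(p):=Z(\psi p)^{-1}S_E(p)Z(p)
$$
has no jump at $I_n$ for $n\ne0,1$. By \eqref{purejump}, it is constant on each of the two pieces into which $I_0$ and $I_1$ cut $K$. The itinerary of any point of $K$ with respect to these two pieces is a Sturmian sequence.

Every matrix in $\mathrm{SL}(2,\R)$ is a product of four matrices of the form $\left(\begin{smallmatrix}s&-1\\1&0\end{smallmatrix}\right)$. Indeed, three factors give all the matrices with a nonzero lower right entry, and one more factor reduces the general case to this one. So the two values of $\widehat S$ are the transfer matrices at energy $0$ of two words of length four. Let $\widehat V$ be the potential obtained by substituting these words in the itinerary of $p$.

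As $Z$ is bounded, a nonzero $\ell^2$ solution of $\cH_pu=Eu$ gives a nonzero $\ell^2$ solution for $\widehat V$ at energy $0$. If the two words are equal, this is impossible because $\widehat V$ is periodic. Otherwise they do not commute, and it is impossible by Theorem \ref{t DL}.
\end{proof}

For several holes we use Gordon's method, in the way it was applied to codings of rotations by Delyon and Petritis \cite{DP} and Kaminaga \cite{Kaminaga}.

\begin{prop}\label{p gordon}
If $\liminf_qq\|q\alpha\|_\T<\frac1{2h}$, then for $\mu$-a.e. $p$, the operator $\cH_p$ has no eigenvalue in $\cZ$.
\end{prop}

\begin{proof}
There are $\varepsilon>0$ and infinitely many integers $q$ such that
$$
h\big(2(1+\varepsilon)q+1\big)\|q\alpha\|_\T\le1-\varepsilon.
$$
For such $q$, let $K_q$ be the set of $p\in K$ such that the short closed interval between $\theta(p)$ and $\theta(p)+q\alpha$ contains no point $\theta(\psi^np_i^+)$ with $|n|\le(1+\varepsilon)q$. Then $\mu(K_q)\ge\varepsilon$. So a set of points $p$ of positive measure belongs to infinitely many $K_q$.

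If $p\in K_q$ and $|j|\le q$, then $\psi^jp$ and $\psi^{j+q}p$ lie in the same $\lfloor\varepsilon q\rfloor$-bridge. Their distance is therefore exponentially small in $q$. Let $E\in\cZ$ and $B:=A_q(E,p)$. By \eqref{subexp} and a telescoping sum,
$$
A_{2q}(E,p)=B^2+o(1),\qquad A_{-q}(E,p)=B^{-1}+o(1).
$$
For any vector $u$, the Cayley-Hamilton theorem gives $\max(\|B^{-1}u\|,\|Bu\|,\|B^2u\|)\ge\frac12\|u\|$. Hence if $p$ belongs to infinitely many $K_q$, no nonzero solution at an energy in $\cZ$ tends to zero at both ends. The set of points $p$ with this property is invariant, so it has full measure by ergodicity.
\end{proof}

\subsection{Proof of the Main Theorem}

We have $|\cZ|=0$ by Corollary \ref{c kotani}, and $|\Sigma\setminus\cZ|=0$ by Proposition \ref{p nuh}. So the compact set $\Sigma$ has zero measure. It has no isolated point by (S1), hence it is a Cantor set. This proves (1).

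Since $\cN(\Sigma\setminus\cZ)=0$, for $\mu$-a.e. $p$ the spectral measures of all the vectors $\delta_n$ give zero mass to $\Sigma\setminus\cZ$. For such $p$, every eigenvalue lies in $\cZ$. By \eqref{subexp}, a nonzero solution at such an energy cannot decay exponentially. This proves (2).

If $h=1$, then $\Sigma\subset\cZ$ by Proposition \ref{p nuh}, and the reverse inclusion holds by (S1). Point (3) then follows from (1) and Proposition \ref{p onehole}. Point (4) follows from (1), (2) and Proposition \ref{p gordon}. \qed

\section{Concluding remarks}

Together with \cite{AKL}, the Main Theorem shows that the two dynamical regimes do have different spectral types. Analytic KAM curves carry absolutely continuous spectrum, and hyperbolic cantori carry none. The hyperbolic regime resembles a Sturmian quasicrystal rather than the localized phase of the almost Mathieu operator. Several questions are not answered here.

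Uniform hyperbolicity is an assumption of our theorem. We do not prove that it holds for all $\lambda>\lambda_{cr}(\alpha)$, and we say nothing about the critical curve. Our method gives no information when $\chi=0$, since the curves $2L=k\chi$ then collapse.

If $\alpha$ is of bounded type and there are several holes, the condition in point (4) may fail. The spectrum still has zero measure, and there is almost surely no exponential localization. However, we do not exclude eigenfunctions with subexponential decay. See \cite{HP} for recent work on Gordon repetitions in codings of rotations.

Finally, we used more than the existence of exponentially asymptotic potentials. Proposition \ref{p jets} requires derivatives of all orders along stable manifolds. Analyticity is then needed to leave the cantorus, in Propositions \ref{p arc} and \ref{p rigid}. It would be interesting to know whether the spectrum still has zero measure when $\psi$ and $v$ are only $C^\infty$ and $v$ is not constant on $K$.

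\end{document}
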